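\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[a4paper, top=3cm, bottom=3cm, left=2.5cm, right=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{notation}{Terminology}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\bX{\mathbb{X}}
\def\bO{\mathbb{O}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\bx{\mathbf{x}}
\def\by{\mathbf{y}}
\def\eps{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\HFK}{\widehat{\operatorname{HFK}}}
\newcommand{\Spinc}{\operatorname{Spin}^c}
\DeclareMathOperator{\ind}{ind}

\title{Knot Floer homology for periodic knots}
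\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a knot of prime period $p$, we show that its knot Floer homology over $\F_p$ has dimension at least that of the quotient knot. The inequality has a graded form, which lifts Murasugi's congruence for the Alexander polynomial. We also prove a version for free periods. Such inequalities were previously known for $p=2$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
Let $\wt K\subset S^3$ be a knot and let $p$ be a prime. We call $\wt K$ \emph{$p$-periodic} if it is preserved by a rotation of order $p$ whose axis does not meet it. Its image $K$ in the quotient sphere is the \emph{quotient knot}. The linking number $\lambda$ of $\wt K$ with the axis is prime to $p$, and we choose orientations so that $\lambda>0$. The classical relation between the two knots is Murasugi's congruence \cite{Murasugi}. Up to a unit, it can be written as
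\begin{equation}\label{eq:murasugi}
(1+t+\dots+t^{p-1})\,\Delta_{\wt K}(t)\equiv(1+t^{\lambda}+\dots+t^{(p-1)\lambda})\,\Delta_K(t^p)\pmod p.
\end{equation}

One would like to know what becomes of such relations when polynomials are replaced by homology groups. Borodzik, Politarczyk and Yozgyur \cite{BPY} constructed an action of the symmetry group on $\mathfrak{sl}_N$-homology and derived a periodicity criterion from it. For Khovanov homology, the groups of $\wt K$ and of $K$ are related by a rank inequality \cite{BPS,SZ}. Symplectic counterparts are proved in \cite{SS,BLM,AHM}.

The Alexander polynomial is the member $N=0$ of the family of polynomials studied in \cite{BPY}, and it is categorified by knot Floer homology \cite{OSknots,Ras}. For period $2$, Hendricks \cite{Hendricks} constructed localization spectral sequences in this theory. Boyle \cite{Boyle}, building on \cite{HLS}, obtained a rank inequality between $\wt K$ and $K$. Bates and Parikh \cite{BaP} treated free period $2$. All of these results rest on localization theorems for involutions in Lagrangian Floer theory.

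For odd primes, Lidman and Manolescu \cite{LM} proved a rank inequality for covers of closed rational homology spheres. Bao, Lawson and Mak \cite{BLM} recently proved a localization theorem for $\Z_p$-actions and applied it to symplectic Khovanov homology. To our knowledge, no relation between the knot Floer homologies of $\wt K$ and $K$ has been available for an odd period. The aim of this article is to prove one for all primes.

\subsection{Main results}
Write $\HFK(K,s)$ for knot Floer homology with coefficients in $\F_p$, in Alexander grading $s$, summed over all Maslov gradings.

\begin{theorem}\label{thm:main}
Let $\wt K$ be a $p$-periodic knot with quotient $K$ and linking number $\lambda$. For $j=0,\dots,p-1$ put $c_j=j\lambda-\frac12(p-1)(\lambda+1)$. Then, for all $s\in\Z$ and all $j$,
\begin{equation}\label{eq:main}
\dim\HFK(K,s)\le\sum_{k=0}^{p-1}\dim\HFK(\wt K,\,ps+c_j+k).
\end{equation}
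In particular, $\dim\HFK(K)\le\dim\HFK(\wt K)$.
\end{theorem}

The Euler characteristics of the two sides of \eqref{eq:main} are the coefficients compared in \eqref{eq:murasugi}. Thus each coefficient of Murasugi's congruence lifts to an inequality. For $p=2$ we recover Boyle's inequality, by a different method.

A knot in $S^3$ has \emph{free period $p$} if it is the preimage of a knot in a lens space $L(p,q)$.

\begin{theorem}\label{thm:free}
Let $\wt K\subset S^3$ be a knot which is the preimage of $K\subset L(p,q)$. Then
\[\dim\HFK(L(p,q),K,\mathfrak s)\le\dim\HFK(\wt K)\]
for every $\Spinc$-structure $\mathfrak s$ on $L(p,q)$.
\end{theorem}

Both theorems come from classical Smith theory, applied to a finite simplicial pair. A large surgery on the axis turns the rotation into a covering of lens spaces. Knots in lens spaces have grid diagrams \cite{BGH}, and the generators of a grid complex form a poset. Sarkar \cite{Sarkar} showed, for grids in $S^3$, that the intervals of this poset are shellable.

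If the poset had a least element, it would be the face poset of a cell complex, and the symmetry would act on that complex. In general it has none. The main new step is to supply one. We tilt the curves of the grid so that they wind densely around the torus, and we add some auxiliary curves. The old poset then becomes a convex subset of a larger one, which has an invariant least element and whose intervals are still homology spheres. No equivariant transversality and no Floer homotopy theory are needed.

We treat knots only, and we keep track of the Maslov grading only modulo $2$.

\subsection{Structure of paper}
Section~\ref{sec:grids} studies the poset of domains on a grid. Section~\ref{sec:hfk} recalls the grid complex of a knot in a lens space and proves the form of the large surgery formula that we need. The main construction is in Section~\ref{sec:periodic}. There we prove Theorem~\ref{thm:free}, and Theorem~\ref{thm:main} up to a shift of gradings. Section~\ref{sec:poly} determines the shift from the Alexander polynomial and draws some consequences.

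\begin{notation}
The prime $p$ is fixed, and all homology has coefficients in $\F=\F_p$. Lens spaces include $S^3$ but not $S^1\times S^2$. The order complex of a poset $Q$ is denoted $|Q|$. The empty complex is the sphere of dimension $-1$.
\end{notation}

\section{Grids, domains and posets}\label{sec:grids}
\subsection{Grids}
\begin{definition}
A \emph{grid} consists of a torus $T=\R^2/\Lambda$, a positively oriented pair of primitive vectors $a,b\in\Lambda$, and two families of $N\ge3$ disjoint closed geodesics: the \emph{$\alpha$-curves}, in direction $a$, and the \emph{$\beta$-curves}, in direction $b$. The \emph{order} of the grid is the order of the group $\Lambda/\langle a,b\rangle$.
\end{definition}

A grid is a Heegaard diagram of a lens space with fundamental group $\Lambda/\langle a,b\rangle$. We think of $a$ as pointing right and of $b$ as pointing up. The $\alpha$-curves cut $T$ into \emph{rows}, the $\beta$-curves cut it into \emph{columns}, and together they cut it into \emph{squares}. Grids of order one are the usual grids for $S^3$.

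A \emph{generator} is a set of $N$ intersection points, one on each $\alpha$-curve and one on each $\beta$-curve. A \emph{domain} from $\bx$ to $\by$ is an integer-valued function $D$ on the set of squares such that, for the four squares around any intersection point $v$,
\begin{equation}\label{eq:corner}
D(\mathrm{NE})+D(\mathrm{SW})-D(\mathrm{NW})-D(\mathrm{SE})=\mathbf 1_{\bx}(v)-\mathbf 1_{\by}(v).
\end{equation}
The Maslov index $\ind D$ is additive under composition of domains.

A \emph{rectangle} from $\bx$ is an embedded closed rectangle, with sides on the curves, whose lower left and upper right corners are in $\bx$ and which contains no other point of $\bx$. It is a domain of index $1$.

\begin{definition}
A domain is \emph{annulus-free} if it is non-negative and vanishes on some square of every row and on some square of every column.
\end{definition}

Fix a generator $\bx_0$. Let $\cP$ be the set of all domains ending at $\bx_0$, ordered pointwise. An element $f\in\cP$ determines its initial generator $\bx_f$, and $g-f$ is a domain from $\bx_g$ to $\bx_f$.

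Let $\wt\Lambda\subset\Lambda$ be a sublattice containing $a$ and $b$. The preimages of the curves form a grid on $\wt T=\R^2/\wt\Lambda$, and the deck group permutes them freely. We always take the preimage of $\bx_0$ as the base generator upstairs. The deck group then acts on the poset $\wt\cP$, and pulling back identifies $\cP$ with the subposet of fixed elements. Annulus-free domains pull back to annulus-free domains.

\subsection{Decomposition into rectangles}
The next lemma is standard for grids of order one. In general a rectangle in the plane may overlap its own translates, so we include a proof.

\begin{lemma}\label{lem:rect}
If $D\neq0$ is an annulus-free domain from $\bx$, then there is a rectangle $R$ from $\bx$ with $R\le D$.
\end{lemma}
\begin{proof}
Lift everything to the plane. For a vertical line $l$ and a row $j$, let $J_l(j)$ be the value of $D$ just to the right of $l$ minus its value just to the left. By \eqref{eq:corner}, as we go up along $l$, the function $J_l$ rises by one at the lifts of $\bx$ and drops by one at the lifts of the final generator. So $J_l$ takes at most two values, and these are consecutive. In particular, no $\beta$-curve carries both a positive and a negative jump.

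Some row contains both a zero and a non-zero square. Hence there are a row $j$ and lines $l,l'$, with $l$ to the left of $l'$, such that $J_l(j)>0>J_{l'}(j)$. Choose them with as few columns as possible between $l$ and $l'$. Let $P$ be the first lift of $\bx$ on $l$ below row $j$, and let $P'$ be the first one on $l'$ above row $j$. They project to different points of $T$.

We claim that $D>0$ on the plane rectangle spanned by $P$ and $P'$. In any row $i$ between row $j$ and $P'$ we have $J_{l'}(i)<0$, so the square to the left of $l'$ is positive. A zero in this row between $l$ and $l'$ would give a positive jump strictly between the two lines, contrary to our choice. The rows between $P$ and row $j$ are treated symmetrically.

Now consider all plane rectangles on which $D>0$ and whose lower left and upper right corners $P,P'$ are lifts of different points of $\bx$. Let $R$ be one of least width. It contains no further lift of $\bx$. Indeed, a lift in the interior would span a narrower such rectangle with $P$ or with $P'$. A lift on a side would be a translate of a corner, and then $D$ would be positive on a whole row or column.

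Finally, suppose that $R$ meets $R+v$ for some non-zero $v=(v_1,v_2)\in\Lambda$. Replacing $v$ by $-v$, we may assume that either $v_1,v_2\ge0$ or $v_1>0>v_2$. In the first case $P+v\in R$, which is impossible. In the second case $P+v$ lies strictly to the left of $P'$, because $P$ and $P'$ project to different $\beta$-curves. These two points span a narrower rectangle contained in $R\cup(R+v)$, which is again impossible. So $R$ embeds in $T$.
\end{proof}

Suppose that $f<g$ in $\cP$ and that $g-f$ is annulus-free. By the lemma, the maximal chains of $[f,g]$ are the decompositions of $g-f$ into a sequence of rectangles, and they all have length $\ind(g-f)$. We read chains from the top down.

\subsection{Intervals in grids of order one}
The following argument is an adaptation of Sarkar's lexicographic shelling \cite{Sarkar}, which concerns domains avoiding the markings of a link diagram.

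\begin{proposition}\label{prop:shell}
Suppose that the grid has order one, $f<g$, and $g-f$ is annulus-free. Then $|(f,g)|$ is a sphere of dimension $\ind(g-f)-2$.
\end{proposition}
\begin{proof}
Number the vertical lines in the plane consecutively by integers, and let $l$ be the column between lines $0$ and $1$. Consider a rectangle with horizontal extent $[i,j]$.
\begin{itemize}
\item If it meets $l$, normalize so that $i\le0<j$, and give it the label $(0,-i,j)$.
\item Otherwise normalize so that $1\le i<j\le N$, and give it the label $(1,i,j)$.
\end{itemize}
Order the labels lexicographically. Different rectangles from one generator have different labels. Call a chain \emph{increasing} if its labels weakly increase.

\smallskip
\emph{Intervals of length two.} We claim that each of these has exactly two maximal chains, and that one of them is increasing. The possible shapes are listed in the proof of \cite[Proposition 2.8]{MOST}. The two rectangles cannot share both $\beta$-curves, since their sum would then contain a row or a column. If they share none, the second chain consists of the same rectangles in the opposite order, and the claim is clear.

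If they share one, the domain is L-shaped, with vertical sides on lines $i<j<k$ and with $k-i<N$. Denote the labels of the extents $[i,j]$, $[j,k]$, $[i,k]$ by $A$, $B$, $C$. Cutting the domain vertically gives one chain, and cutting it horizontally gives the other. Comparing the resulting permutations shows that a chain $(A,B)$ is paired with $(C,A)$ or $(B,C)$, and that a chain $(B,A)$ is paired with $(A,C)$ or $(C,B)$. If $l$ lies between $j$ and $k$, then $B<C<A$. In all other cases $A<C<B$. Either way, one chain of each pair is increasing.

\smallskip
\emph{An increasing chain starts with the least available label.} Let $R_1,\dots,R_m$ be an increasing chain from $\bx$ with sum $D$, and let $R_0\le D$ be a rectangle from $\bx$. Suppose that all of $R_1,\dots,R_m$ have larger labels than $R_0$. Write $R_0=[i,j]\times[c,d]$, normalized as above.

Let $R_1,\dots,R_k$, with $k\ge0$, be the rectangles whose labels agree with that of $R_0$ in the first two entries. They are wider than $R_0$, and they move the point $(i,c)$ upwards along line $i$. They do not move the point $(j,d)$ and cannot contain it. So they are stacked between heights $c$ and $c'$ for some $c\le c'<d$, and after them the generator contains $(i,c')$.

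Let $S$ be the square of $R_0$ just above height $c'$ which lies in column $l$, if $R_0$ meets $l$, and just to the right of line $i$ otherwise. None of $R_1,\dots,R_k$ covers $S$. If $R_0$ misses $l$, then the later rectangles lie between lines $i+1$ and $N$, so they miss $S$.

If $R_0$ meets $l$, consider the later rectangles which meet $l$. They come immediately after $R_k$, and line $i$ passes through their interiors. So they do not move $(i,c')$, and if one of them covered $S$, it would contain this point. The remaining rectangles miss $l$. In both cases $D(S)=0$, which contradicts $R_0\le D$.

\smallskip
\emph{Conclusion.} Build a chain by always choosing the least available label. This chain is increasing. For if two consecutive labels decreased, the other chain of that interval of length two would be increasing, and so it would start with a smaller label. By the previous step, there is no other increasing chain. The same holds in every subinterval, so we have an EL-labelling, and $|(f,g)|$ is shellable \cite{Bj80}. Since every interval of length two has exactly two interior elements, this shellable complex is a sphere \cite{Bj84}.
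\end{proof}

\subsection{Signs and cell complexes}
Regard a grid as a Heegaard diagram, and choose a coherent orientation system \cite{OSclosed,SarkarSigns}. A rectangle $R$ has a unique holomorphic representative \cite{SW}, which is counted with a sign $\eps(R)$. An annulus-free domain $D$ of index two admits neither boundary degenerations nor sphere bubbles. Counting the ends of its moduli space gives
\begin{equation}\label{eq:signs}
\sum_{R_1+R_2=D}\eps(R_1)\eps(R_2)=0.
\end{equation}

Let $f<g$ with $g-f$ annulus-free. Define $z(f,g)$ to be the sum of all top-dimensional simplices of $|(f,g)|$, each multiplied by the product of the signs of the corresponding rectangles. By \eqref{eq:signs}, it is a cycle. Every maximal chain occurs in it with coefficient $\pm1$.

\begin{proposition}\label{prop:sphere}
Suppose that the order of the grid is a power of $p$. If $f<g$ and $g-f$ is annulus-free, then the reduced homology of $|(f,g)|$ is one-dimensional and is spanned by $z(f,g)$.
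\end{proposition}
\begin{proof}
Pull back to the grid of order one on $\R^2/\langle a,b\rangle$. By Proposition~\ref{prop:shell}, $|(f,g)|$ is the fixed set of a $p$-group acting on a sphere. By Smith's theorem \cite[Chapter III]{Bredon}, it has the $\F$-homology of a sphere. The non-zero top-dimensional cycle $z(f,g)$ must then span its reduced homology.
\end{proof}

\begin{corollary}\label{cor:cells}
Suppose that the order of the grid is a power of $p$, and let $u\in\cP$. Let $Q_0\subset Q$ be finite sets of elements $h>u$ with $h-u$ annulus-free, both closed under passing to smaller elements above $u$. Then $H_*(|Q|,|Q_0|)$ is the homology of the complex with basis $Q\setminus Q_0$, in which $h$ has degree $\ind(h-u)-1$ and
\[\partial h=\sum_R\eps(R)\,(h-R).\]
The sum is over the rectangles $R$ from $\bx_h$ such that $h-R\in Q\setminus Q_0$, and $h-R$ denotes a basis element.
\end{corollary}
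\begin{proof}
Filter $Q$ by the index. Adding an element $h$ attaches a cone on $|(u,h)|$. By Proposition~\ref{prop:sphere}, this cone contributes a single relative class $e_h$, the cone on $z(u,h)$, in degree $\ind(h-u)-1$. So these classes form a cellular chain complex for the pair. The boundary of $e_h$ is $z(u,h)$, and grouping its chains by their first rectangle gives $\sum_R\eps(R)e_{h-R}$.
\end{proof}

\section{Knot Floer homology and surgeries}\label{sec:hfk}
\subsection{The grid complex}\label{sub:gridcx}
Let $K$ be an oriented knot in a rational homology sphere $Y$, with meridian $\mu$. The group $\HFK(Y,K)$ is the direct sum of groups $\HFK(Y,K,\xi)$, indexed by the set $\Spinc(Y,K)$ of relative $\Spinc$-structures \cite{OSrational}. This set is affine over $H_1(Y\setminus K;\Z)$, and only the affine structure will matter.

If $Y$ is a lens space, then $K$ can be presented by a grid together with two sets $\bO,\bX$ of squares, each having one square in every row and in every column \cite{BGH}. Let $C^-$ be the free module on the generators over $\F[U_O:O\in\bO]$. Its differential counts the rectangles $R$ which miss $\bX$, with weights $\eps(R)\prod_OU_O^{R(O)}$. We use the following standard facts. They are proved in \cite{MOS,BGH}; see \cite{SarkarSigns,AE,Celoria} for integer coefficients.
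\begin{enumerate}[label=(G-\arabic*)]
\item\label{G1} Every monomial $\bx U^m$, with $m\in\Z^{\bO}$, has a class in $\Spinc(Y,K)$, and every class occurs. Multiplication by $U_O$ subtracts $\mu$. The difference of the classes of two generators is represented by a cycle of arcs joining them along the $\alpha$-curves and back along the $\beta$-curves.
\item\label{G2} Monomials $\bx U^m$ and $\by U^{m'}$ have the same class if and only if there is a domain $D$ from $\bx$ to $\by$ with $D|_{\bX}=0$ and $D|_{\bO}=m'-m$. Such a domain is unique.
\item\label{G3} For every $O\in\bO$, the homology of $C^-/U_OC^-$ in class $\xi$ is $\HFK(Y,K,\xi)$.
\end{enumerate}
Since $\mu$ has infinite order, $C^-$ is finite-dimensional in each class.

\subsection{Large surgeries}
The next statement is a version of the large surgery formula \cite[Section 4]{OSknots}, \cite{Ras}, in which the basepoints belong to a second knot. We go through the usual argument, because we need to know how the gradings correspond.

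\begin{lemma}\label{lem:surgery}
Let $K\cup A\subset S^3$ be a link with linking number $\lambda>0$ and meridians $\mu,\nu$. Let $Y_n$ be the result of $n$-surgery on $A$, so that
\[H_1(Y_n\setminus K;\Z)=(\Z\mu\oplus\Z\nu)/(\lambda\mu+n\nu).\]
There is a constant $C$ such that, for every $n>2C$ and a suitable $\xi_0\in\Spinc(Y_n,K)$,
\[\HFK(Y_n,K,\xi_0+s\mu+r\nu)\cong\HFK(K,s)\qquad\text{for all $s\in\Z$ and $C\le r\le n-C$.}\]
These isomorphisms preserve the $\Z_2$-grading up to a common shift.
\end{lemma}
\begin{proof}
Choose a genus $g$ diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,w,z)$ for $K$, in which $\alpha_1$ is a meridian of $K$ with $w$ and $z$ on its two sides, and $\beta_g$ is a meridian of $A$. For $i<g$, let $\gamma_i$ be a small Hamiltonian translate of $\beta_i$. Let $\gamma_g$ be the $n$-framed longitude, obtained from a fixed longitude by winding $n$ times in a thin collar on one side of $\beta_g$. Then $(\Sigma,\boldsymbol\alpha,\boldsymbol\gamma,w,z)$ is a diagram for $(Y_n,K)$.

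Each generator $\bx$ of the first diagram, of Alexander grading $s(\bx)$, gives generators $\bx_1,\dots,\bx_n$ of the second, which have a point in the collar. Their intersection signs agree with that of $\bx$, up to a common sign. For a suitable origin $\xi_0$ and direction of numbering, the class of $\bx_k$ is
\[\xi_0+s(\bx)\mu+(k+\kappa(\bx))\nu,\]
where the integer $\kappa(\bx)$ does not depend on $n$. Any other generator is joined to some $\bx_1$ or $\bx_n$ by arcs independent of $n$. Its class is therefore $\xi_0+s\mu+r\nu$ with $|r|$ bounded independently of $n$. So, for large $C$ and $C\le r\le n-C$, the generators of class $\xi_0+s\mu+r\nu$ are exactly the $\bx':=\bx_{r-\kappa(\bx)}$ with $s(\bx)=s$.

Consider the chain map from the complex in this class to the complex of $K$ in grading $s$, which counts holomorphic triangles missing $w$ and $z$. Since $\lambda\ne0$, the only triply periodic domains missing $w$ and $z$ are sums of the thin domains between $\beta_i$ and $\gamma_i$, $i<g$. There is a unique triangle $\psi_{\bx}$ from $\bx'$ to $\bx$ supported in the collar and the thin regions. It has a unique holomorphic representative, and no other non-negative triangle from $\bx'$ is supported there.

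Choose an area form for which the thin periodic domains have signed area $0$, each $\psi_{\bx}$ has area less than $1$, and every region not contained in the collar or in a thin region has area at least $1$. Any two generators $\bx',\by'$ are joined by a unique domain $\phi$ missing $w$ and $z$. Write its area as $E(\bx')-E(\by')$. A triangle from $\bx'$ to $\by$ differs from $\phi+\psi_{\by}$ by thin periodic domains. If it is non-negative and is not $\psi_{\bx}$, its area is at least $1$, so that $E(\by')<E(\bx')$. The chain map is thus triangular with diagonal entries $\pm1$, and it is an isomorphism.
\end{proof}

\section{Knot Floer homology for periodic knots}\label{sec:periodic}
\subsection{Covers of lens spaces}
Let $\pi\colon\wt Y\to Y$ be a connected $p$-fold cover of a lens space, with deck group $G=\Z_p$. Let $K\subset Y$ be a knot whose preimage $\wt K$ is connected. Present $K$ by a marked grid on $T=\R^2/\Lambda$. The cover corresponds to a sublattice $\wt\Lambda\subset\Lambda$ of index $p$ which contains $a$ and $b$, and the preimage of the marked grid presents $\wt K$. Denote its complex by $\wt C^-$.

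We pull back a monomial by taking the preimage of the generator and replacing each $U_O$ by the product of the variables of the $p$ lifts of $O$. By \ref{G1} and \ref{G2}, this defines a map
\[\pi^*\colon\Spinc(Y,K)\to\Spinc(\wt Y,\wt K),\]
which is affine over the transfer homomorphism. The transfer of $\mu$ is $p\wt\mu$.

\begin{theorem}\label{thm:lens}
For every $\xi\in\Spinc(Y,K)$,
\[\dim\HFK(Y,K,\xi)\le\sum_{k=0}^{p-1}\dim\HFK(\wt Y,\wt K,\pi^*\xi+k\wt\mu).\]
Moreover, the Euler characteristics of the two sides agree modulo $p$, up to sign.
\end{theorem}

Fix $O\in\bO$. Let $U_1,\dots,U_p$ be the variables of its lifts, and put $W=U_1\cdots U_p$. The theorem follows from a key lemma.

\begin{lemma}\label{lem:key}
There is a finite simplicial pair $(Z,Z_0)$ with a simplicial action of $G$ such that
\begin{itemize}
\item $H_*(Z,Z_0)$ is the homology of $\wt C^-/W\wt C^-$ in class $\pi^*\xi$;
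\item $H_*(Z^G,Z_0^G)$ is the homology of $C^-/U_OC^-$ in class $\xi$.
\end{itemize}
Both identifications preserve the $\Z_2$-grading up to a shift.
\end{lemma}

The proof of the lemma is given in Subsection~\ref{sub:key}.

\begin{proof}[Proof of Theorem~\ref{thm:lens}]
Smith theory \cite[Chapter III]{Bredon} gives
\[\dim H_*(Z^G,Z_0^G)\le\dim H_*(Z,Z_0),\qquad\chi(Z^G,Z_0^G)\equiv\chi(Z,Z_0)\pmod p.\]
By \ref{G3}, the homology of the fixed pair is $\HFK(Y,K,\xi)$. Filter $\wt C^-/W\wt C^-$ by the images of $U_1\cdots U_k$ for $k=0,\dots,p$. In class $\pi^*\xi$, the $k$-th quotient is isomorphic to $\wt C^-/U_{k+1}\wt C^-$ in class $\pi^*\xi+k\wt\mu$, by a map of even degree. Its homology is $\HFK(\wt Y,\wt K,\pi^*\xi+k\wt\mu)$, again by \ref{G3}. Both statements follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
The relative classes lying over $\mathfrak s$ are $\xi+s\mu$, $s\in\Z$, for some $\xi$. Their pull-backs are $\pi^*\xi+ps\wt\mu$. So, if we sum the inequality of Theorem~\ref{thm:lens} over $s$, each Alexander grading of $\wt K$ occurs exactly once on the right.
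\end{proof}

\subsection{Rotations}
We return to a $p$-periodic knot $\wt K\subset S^3$ with quotient $K$. Write the symmetrized Alexander polynomials as $\Delta_K=\sum d_st^s$ and $\Delta_{\wt K}=\sum\wt d_st^s$.

\begin{proposition}\label{prop:shift}
There is an integer $c$ such that, for all $s\in\Z$ and $j=0,\dots,p-1$,
\begin{align}
\dim\HFK(K,s)&\le\sum_{k=0}^{p-1}\dim\HFK(\wt K,\,ps+c+j\lambda+k),\label{eq:ineq}\\
d_s&\equiv\pm\sum_{k=0}^{p-1}\wt d_{ps+c+j\lambda+k}\pmod p.\label{eq:cong}
\end{align}
\end{proposition}
\begin{proof}
Let $\wt A$ be the axis and $A$ its image. Both are unknots. The quotient map restricts to an unbranched cover of their complements, and the slope $pn$ on $A$ lifts to the slope $n$ on $\wt A$. So it extends to a $p$-fold cover of lens spaces
\[\wt Y=S^3_n(\wt A)\longrightarrow Y=S^3_{pn}(A),\]
in which $\wt K$ is the preimage of $K$. The transfer sends $\mu$ to $p\wt\mu$, and it sends the meridian $\nu$ of $A$ to the meridian $\wt\nu$ of $\wt A$.

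Both $K\cup A$ and $\wt K\cup\wt A$ have linking number $\lambda$. Take an integer $C$ for which Lemma~\ref{lem:surgery} holds for both links, and take $n>4C$. Let $\xi_0$ and $\wt\xi_0$ be the origins given by the lemma, and write $\pi^*\xi_0=\wt\xi_0+s_0\wt\mu+r_0\wt\nu$. If $r+r_0=in+r'$, then the relation $n\wt\nu=-\lambda\wt\mu$ gives
\[\pi^*(\xi_0+s\mu+r\nu)=\wt\xi_0+(ps+s_0-i\lambda)\wt\mu+r'\wt\nu.\]

As $r$ runs from $C$ to $pn-C$, the number $r+r_0$ runs through an interval of length $pn-2C$. Since $n>4C$, this interval meets $[in+C,(i+1)n-C]$ for $p$ consecutive values of $i$. For each of them, choose $r$ accordingly. Lemma~\ref{lem:surgery} then applies to both sides of Theorem~\ref{thm:lens}, for every $s$. This gives \eqref{eq:ineq} and \eqref{eq:cong}, where $c$ is the least of the $p$ numbers $s_0-i\lambda$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}\label{sub:key}
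Choose a monomial $\bx_0U^{m_0}$ of class $\xi$, possibly with negative exponents. We use $\bx_0$ and its preimage $\wt\bx_0$ as base generators.

Let $\cS$ be the finite set of monomials of $\wt C^-$ of class $\pi^*\xi$, all of which have non-negative exponents. Let $\cS^\circ\subset\cS$ consist of those not divisible by $W$. By \ref{G2}, each $\sigma\in\cS$ is joined to the pull-back of $\bx_0U^{m_0}$ by a unique domain $D_\sigma$, which vanishes on the lifts of $\bX$. This embeds $\cS$ in $\wt\cP$, equivariantly. If $D_\tau\le D_\sigma$, then the exponents of $\tau$ are at least those of $\sigma$. Subtracting from $D_\sigma$ a rectangle which misses the lifts of $\bX$ gives another element of $\cS$, and these rectangles are the terms of the differential.

If $\sigma$ is invariant, then $D_\sigma$ is invariant and descends to $T$. Hence the invariant elements of $\cS^\circ$ are exactly the pull-backs of the monomials of $C^-$ of class $\xi$ which are not divisible by $U_O$.

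We will embed $\cS$ in the poset of a new grid, to which Corollary~\ref{cor:cells} applies. Fix a round disc $B\subset T$ in the interior of one of the squares of $\bX$. Fix also a concentric disc $B_0$, small enough to lie inside a parallelogram contained in $B$ whose sides are nearly parallel to $a$ and $b$.

\medskip
\textbf{Step 1. Tilting the curves.}
We claim that there are arbitrarily long primitive vectors $a',b'\in\Lambda$, with directions arbitrarily close to those of $a$ and $b$, such that
\[a',b'\in\wt\Lambda\quad\text{and}\quad\Lambda/\langle a',b'\rangle\text{ is a $p$-group.}\]
Complete $a$ to a basis $a,e$ of $\Lambda$, and put $a'=(1+pM)a+pe$ with $M$ large. This vector is primitive, and it lies in $\wt\Lambda$ because $p\Lambda\subset\wt\Lambda$. Complete $a'$ to a basis $a',e'$, with $e'$ on the same side of $a'$ as $b$, and put $b'=ja'+p^me'$ with $p\nmid j$. For large $m$ we can choose $j$ so that the direction of $b'$ is close to that of $b$. This proves the claim.

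Replace each $\alpha$-curve in $T$ by a closed geodesic in direction $a'$ which passes very close to its point of $\bx_0$. Choose these geodesics generically, so that they are disjoint. Do the same for the $\beta$-curves, using $b'$. Let $\bx_0'$ be the generator next to $\bx_0$, and lift the new curves to $\wt T$.

For $\sigma\in\cS$, the boundary of $D_\sigma$ consists of one geodesic path on each old curve, starting at the point of $\wt\bx_0$ on that curve. These paths may wind around their curves several times. They meet in pairs at the points of the generator of $\sigma$. As $\cS$ is finite, their lengths are bounded.

If the tilt is small enough, the corresponding paths on the new curves stay close to the old ones, and they meet in pairs near the old endpoints. Moving the boundary of $D_\sigma$ to these paths gives a domain $D'_\sigma$ on the new grid, ending at the preimage of $\bx_0'$. It agrees with $D_\sigma$ outside a thin neighbourhood of the old curves. In particular, it vanishes on the preimage of $B$. The two domains differ by thin slivers of bounded length, one along each path. So there is an integer $L\ge1$, independent of the tilt, such that
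\begin{equation}\label{eq:bound}
|D'_\sigma|\le L\qquad\text{for all }\sigma\in\cS.
\end{equation}

We take $a'$ and $b'$ so long that every closed geodesic of $T$ in either direction meets the interior of $B_0$.

\medskip
\textbf{Step 2. A common lower bound.}
Choose generic parallelograms $S_1,\dots,S_L$, with sides parallel to $a'$ and $b'$, such that $B_0\subset S_k\subset\operatorname{int}B$. Add to the new grid the $4L$ closed geodesics which contain their sides. Add the upper left and lower right corners of every $S_k$ to $\bx_0'$. Add the lifts of these corners to all the generators constructed in Step~1.

From now on, the new grid means the enlarged one. Let $\cP'$ and $\wt\cP'$ be its posets on $T$ and on $\wt T$. In both cases the order of the grid is a power of $p$. We have a map
\[\Phi\colon\cS\to\wt\cP',\qquad\Phi(\sigma)=D'_\sigma.\]
It is equivariant. It is also injective, since $D'_\sigma$ and $D_\sigma$ agree at the centres of the old squares.

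Consider the function
\[u=S_1+\dots+S_L-L\cdot T\]
on the new squares of $T$. By \eqref{eq:corner}, it is an element of $\cP'$. Its initial generator is obtained from the base generator by replacing the added corners of each $S_k$ with the other two corners. We denote the pull-back of $u$ by the same letter.

For $\sigma\in\cS$, the domain $\Phi(\sigma)-u$ is non-negative. Outside the preimage of $B$ this follows from \eqref{eq:bound}, and inside it $\Phi(\sigma)$ vanishes. Moreover, $\Phi(\sigma)-u$ is zero on the preimage of $B_0$, which meets every new row and every new column. Therefore
\begin{equation}\label{eq:lower}
u<\Phi(\sigma),\quad\text{and }\Phi(\sigma)-u\text{ is annulus-free, for all }\sigma\in\cS.
\end{equation}

\medskip
\textbf{Step 3. Comparing the two grids.}
Let $D_\sigma-D_\tau$ be an old rectangle, with $\sigma,\tau\in\cS$. It misses the preimage of $B$, where the added points lie. So, for a small tilt, $\Phi(\sigma)-\Phi(\tau)$ is a new rectangle.

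We compare their signs. Represent the finitely many classes $D_\sigma-D_\tau$, for all $\sigma,\tau\in\cS$, by Whitney discs. Their boundaries run along arcs of bounded length, so the discs can be carried along the tilting. The added points contribute constant components. This identifies the old and new determinant lines, compatibly with gluing, and the holomorphic representative of a rectangle varies continuously in the process.

The old and new orientation systems thus differ on these classes by a function $\eta\colon\cS\times\cS\to\{\pm1\}$ satisfying $\eta(\sigma,\tau)\eta(\tau,\rho)=\eta(\sigma,\rho)$. Such a function has the form $\eta(\sigma,\tau)=\eta_0(\sigma)\eta_0(\tau)$. After changing the signs of some basis elements of $\wt C^-$, we may therefore assume that old and new rectangles have the same signs.

Next we show that no new elements or rectangles appear between elements of $\Phi(\cS)$:
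\begin{equation}\label{eq:convex}
\text{if $\Phi(\tau)<\Phi(\sigma)$, then every maximal chain of $[\Phi(\tau),\Phi(\sigma)]$ is the image of a chain in $\cS$.}
\end{equation}
Comparing values at the centres of the old squares gives $D_\tau<D_\sigma$. The domain $D_\sigma-D_\tau$ vanishes on the lifts of $\bX$, so it is annulus-free in the old grid. By Lemma~\ref{lem:rect}, it decomposes into old rectangles, and all intermediate elements belong to $\cS$.

Each such decomposition is sent by $\Phi$ to a maximal chain of the new interval. As the signs agree, $\Phi$ sends the old cycle $z(D_\tau,D_\sigma)$ to a non-zero top-dimensional cycle of $|(\Phi(\tau),\Phi(\sigma))|$. By \eqref{eq:lower}, Proposition~\ref{prop:sphere} applies to this interval. So our cycle is a multiple of $z(\Phi(\tau),\Phi(\sigma))$, in which every maximal chain occurs. This proves \eqref{eq:convex}.

The whole of this step applies equally on $T$, with the invariant elements of $\cS$ in place of $\cS$.

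\medskip
\textbf{Step 4. The simplicial pair.}
Put
\[Q=\{h\in\wt\cP':u<h\le\Phi(\sigma)\text{ for some }\sigma\in\cS\},\qquad Q_0=Q\setminus\Phi(\cS^\circ).\]
These are finite $G$-invariant posets. By \eqref{eq:lower}, $h-u$ is annulus-free for every $h\in Q$.

The set $Q_0$ is closed under passing to smaller elements of $Q$. Indeed, suppose that $h\in Q$ and $h\ge\Phi(\tau)$ with $\tau\in\cS^\circ$. By \eqref{eq:convex}, $h=\Phi(\rho)$ for some $\rho\in\cS$ with $D_\rho\ge D_\tau$. The exponents of $\rho$ are at most those of $\tau$, so $\rho\in\cS^\circ$.

Set $(Z,Z_0)=(|Q|,|Q_0|)$. By Corollary~\ref{cor:cells}, its homology is computed by a complex with basis $\cS^\circ$, whose differential counts new rectangles. By Step~3, this is $\wt C^-/W\wt C^-$ in class $\pi^*\xi$.

The fixed pair is $(|Q^G|,|Q_0^G|)$, and $Q^G$ and $Q_0^G$ are subsets of $\cP'$ which satisfy the hypotheses of Corollary~\ref{cor:cells}. Since $\Phi$ is injective and equivariant, $Q^G\setminus Q_0^G$ corresponds to the invariant elements of $\cS^\circ$. By Step~3 on $T$, the resulting complex is $C^-/U_OC^-$ in class $\xi$. In both cases the degree is the Maslov index up to a constant, which gives the statement about gradings. \qed

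\section{Polynomial invariants}\label{sec:poly}
\subsection{The shift of gradings}
The symmetry of the Alexander polynomial determines the integer $c$ of Proposition~\ref{prop:shift}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $I$ be the set of exponents of the non-zero terms of $\Delta_K$ modulo $p$. It is symmetric about $0$, and it is non-empty because $\Delta_K(1)=1$. Let $\wt I$ be the corresponding set for
\[(1+t^{-1}+\dots+t^{1-p})\,\Delta_{\wt K}(t)=\sum_m\Bigl(\sum_{k=0}^{p-1}\wt d_{m+k}\Bigr)t^m.\]
It is symmetric about $-\frac12(p-1)$.

Since $\lambda$ is prime to $p$, the numbers $c+j\lambda$, $0\le j<p$, represent all residues modulo $p$. Hence \eqref{eq:cong} shows that
\[\wt I=\{ps+c+j\lambda: s\in I,\ 0\le j<p\}.\]
Adding the least and the greatest elements of this set gives $2c+(p-1)\lambda=-(p-1)$. So $c+j\lambda=c_j$, and \eqref{eq:ineq} becomes \eqref{eq:main}. For the last assertion, fix $j$ and sum over $s$. Each Alexander grading of $\wt K$ then occurs exactly once on the right.
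\end{proof}

\subsection{Periodicity criterion}
We collect some consequences. They hold for every prime, including $p=3$, for which the criterion of \cite{BPY} gives no obstruction. Part~(c) uses the fact that knot Floer homology over any field detects the genus \cite{Juhasz}.

\begin{corollary}
Let $\wt K$ be a periodic knot with quotient $K$.
\begin{enumerate}[label=(\alph*)]
\item If the period is a power of $p$, then $\dim\HFK(K)\le\dim\HFK(\wt K)$.
\item If the period is $p$ and $\wt K$ is alternating, then the coefficients of the two Alexander polynomials satisfy
\[|d_s|\le\sum_{k=0}^{p-1}|\wt d_{ps+c_j+k}|\qquad\text{for all $s$ and $j$.}\]
\item If the period is $p$, then $g(\wt K)\ge p\,g(K)+\frac12(p-1)(\lambda-1)$. If equality holds, then
\[\dim\HFK(K,g(K))\le\dim\HFK(\wt K,g(\wt K)).\]
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), factor the quotient map into quotients by rotations of order $p$, and apply Theorem~\ref{thm:main} to each. For (b), note that $|d_s|\le\dim\HFK(K,s)$, whereas $\dim\HFK(\wt K,m)=|\wt d_m|$ for an alternating knot \cite{OSalt}.

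For (c), take $s=g(K)$ and $j=p-1$ in \eqref{eq:main}. The left-hand side is non-zero, and the lowest grading on the right is $p\,g(K)+\frac12(p-1)(\lambda-1)$. If this number equals $g(\wt K)$, the other terms on the right vanish.
\end{proof}

The genus bound in (c) is due to Edmonds \cite{Edmonds}, who proved it using least area surfaces. Hendricks \cite{Hendricks} recovered it from knot Floer homology for $p=2$.

\end{document}
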